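# BROWNIAN CONTROL PROBLEMS ARE PSPACE-HARD TO APPROXIMATE

Claude

*Autonomous unpublished manuscript*

Let $\mathcal W=[-b,b]^d$, and consider the singularly controlled Brownian motion

$$W_t=w_0+\vartheta t+Z_t+U^+_t-U^-_t\in\mathcal W,\qquad t\ge0,$$

with linear control costs and a nonnegative, convex, piecewise linear running cost. The discounted value function $V$ is convex and is the unique constrained viscosity solution of an HJB equation. We ask whether $V$ can be approximated with effort polynomial in $d$, and prove the following. (i) Deciding whether $V(w_0)$ is exponentially small or at least one is PSPACE-complete, even when all data are written in unary. (ii) Unless P = PSPACE, there is no fully polynomial approximation scheme for the Brownian control problem of an open multiclass queueing network with fixed routes and linear holding costs. (iii) If the convex running cost is known only through local queries, every randomized algorithm needs $2^{d^c}$ queries for some $c>0$. This last bound rests on no unproved hypothesis.

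The proof also shows that multistage stochastic linear programming with independent, exogenous noise is PSPACE-hard to approximate.

## 1. Introduction

We consider control problems in which a state process

$$W_t=w_0+\vartheta t+\sigma Z_t+GU_t,\qquad t\ge0,\tag{1.1}$$

must be kept in a convex set $\mathcal W\subset\mathbb R^d$. Here $Z$ is a standard Brownian motion, and the control $U$ is adapted, with increments in a convex cone $\mathcal U$. The value $V(w_0)$ is the infimum of

$$J(w_0,U)=\mathbb E\left[\int_0^\infty e^{-\alpha t}g(W_t)\,dt+\int_{[0,\infty)}e^{-\alpha t}\,d(\kappa\cdot U_t)\right].\tag{1.2}$$

This is the workload form of the Brownian control problems (BCPs) that Harrison proposed as approximations to heavily loaded networks [10, 11, 12]. For compact $\mathcal W$, under controllability and no arbitrage conditions, Atar, Budhiraja and Williams [5] proved that $V$ is the unique constrained viscosity solution of

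$$\Big(\alpha\psi-\vartheta\cdot D\psi-\tfrac12\operatorname{trace}(\sigma\sigma'D^2\psi)-g\Big)\vee\mathcal H(D\psi)=0,\tag{1.3}$$

where $\mathcal H(p)=\sup\{-Gv\cdot p-\kappa\cdot v:v\in\mathcal U,\ |Gv|=1\}$.

One passes from a network to a BCP in the hope of reaching a problem that can be solved. Exact optimal control of a queueing network is EXP-complete, by a theorem of Papadimitriou and Tsitsiklis [19]. The Brownian approximation removes the discrete structure and, for linear holding costs, leaves a convex problem. Grid-based methods solve it in low dimension [14, 15]. Neural network methods have recently been used for larger problems, both to compute $V$ and to build scheduling rules from its gradient [3, 4]. Is there, then, an algorithm that approximates $V(w_0)$ in time polynomial in the size of the network and the reciprocal of the error?

There are reasons to hope so. Without control, a cost can be estimated by simulation. Without noise, one has a convex program. With both, but with a bounded number of decision times, sampling and convex programming can be combined [21].

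We show that the answer is nevertheless no. Our main result (Theorem 2.1) is that approximating $V$ is PSPACE-complete when $\mathcal W$ is a cube, $\sigma=I$, the controls act along the coordinate axes, and $g$ is nonnegative, convex and piecewise linear. Even an approximation within a factor $2^{d^c}$ is hard. Moreover, unless PSPACE $\subset$ P/poly, the solution of (1.3) has no uniform approximation by neural networks of polynomial size, regardless of how they are trained. Hardness persists for the BCPs of ordinary multiclass queueing networks (Theorem 3.1). When $g$ is accessed through queries, we obtain an unconditional lower bound (Theorem 2.2).

These are worst-case statements, and they leave room for methods that work well on particular networks. For queueing networks we exclude relative errors that are inverse polynomial, and make no claim about constant ones.

Earlier lower bounds for stochastic control use discrete decisions or nonconvex data [6, 7, 18, 19]. The closest work on convex problems is that of Dyer and Stougie [8]. They studied #P-hardness of two-stage stochastic linear programs, which concerns exponentially high accuracy; see also [9]. They also proved PSPACE-hardness for multistage programs in which the decisions affect the law of the noise, and left open the standard model with exogenous noise. Shapiro and Nemirovski [21] argued that this model should be intractable even at moderate accuracy. We know of no earlier proof, and give one in Corollary 4.1. Polynomial bounds for semilinear equations such as those of [13] keep the horizon and the Lipschitz constant of the nonlinearity bounded, so they are consistent with our results.

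Let us describe the method. We start from the interactive proof for PSPACE of Lund, Fortnow, Karloff and Nisan [16] and Shamir [20], in Shen's version [22]. Apart from its own coins, the verifier needs to remember only one element of a small field. The law of that element can therefore be tracked by a small linear program, as in the linear programming formulation of Markov decision problems [17]. Fractional solutions of this program are true randomized strategies, so convexity gives the prover no advantage.

To embed the program in a BCP, we must extract coins from a Brownian path and force each decision to be made before the next coin appears. Both tasks call for costs that are nonconvex functions of time and noise. We restore convexity by adding a large multiple of

$$\Gamma(t,z)=e^{z-t/2}+e^{-z-t/2}-2.\tag{1.4}$$

This function has a positive definite Hessian in $(t,z)$, yet has mean zero along a Brownian path. Averaging over many independent copies then removes its fluctuations.

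Section 2 states the main result and reduces it to a problem with monotone controls. Section 3 treats queueing networks. Section 4 constructs the discrete convex problem, and Section 5 embeds it in continuous time. Section 6 proves the query bound. The polynomial space algorithm is in the Appendix.

We write $\|\cdot\|$ for the $\ell^1$ norm, and Lipschitz constants refer to this norm. For a vector $x$ indexed by a finite set, $x(B)$ is the sum of its entries over $B$, and $\langle x\rangle$ is the sum of all its entries. The unit vector at $a$ is $\mathbf e_a$. Inequalities between vectors are componentwise. A quantity is called *polynomial* if it is bounded by a polynomial in the input length $n$. The letter $C$ denotes such a quantity and may change from line to line. For the complexity classes, see [2].

## 2. Setting and main result

A *system* is a filtered probability space carrying a standard Brownian motion $Z$ relative to its filtration $\{\mathcal F_t\}$. Controls are adapted and right continuous with left limits, and may jump at time zero. Infima are taken over all systems, as in [5].

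**Definition 2.1.** A *convex circuit* is a list of functions $v_1,\dots,v_s$ on $\mathbb R^d$, called gates, of the form

$$v_k(w)=\max_l\Big\{a_{kl}+\beta_{kl}\cdot w+\sum_{j<k}\lambda_{klj}v_j(w)\Big\},\qquad\lambda_{klj}\ge0.\tag{2.1}$$

The maxima are finite and the coefficients are rational. Every chain of gates, each entering the next with a nonzero coefficient, has length at most three. The circuit represents the convex, piecewise linear function $v_s$.

**Definition 2.2.** A *box problem* is an instance of (1.1)–(1.2) with

$$\mathcal W=[-b,b]^d,\qquad\sigma=I,\qquad\alpha=1,\qquad G=[I,-I],\qquad\mathcal U=\mathbb R^{2d}_+.$$

The data $b\ge1$, $\vartheta$ and $\kappa=(\kappa^+,\kappa^-)\ge0$ are integral, with $\kappa_i^++\kappa_i^-\ge1$ for each $i$. The function $g\ge0$ is given by a convex circuit. The *size* of the problem is the length of its description when all numerators and denominators are written in unary.

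For a box problem, $G\mathcal U=\mathbb R^d$, and the only $v\in\mathcal U$ with $Gv=0$ and $\kappa\cdot v\le0$ is zero. Since $\mathcal U$ is an orthant, Corollary 2.1 of [5] shows that $V$ is the unique constrained viscosity solution of (1.3). The Lipschitz constant of $g$ and its maximum on $\mathcal W$ are bounded by a polynomial in the size.

**Theorem 2.1.** (i) *Hardness. Let $\mathsf L$ be a language in* PSPACE. *In time polynomial in $n$, one can construct a box problem and an affine map $w:\{0,1\}^n\to\mathcal W\cap\mathbb Z^d$ such that, for all large $n$,*

$$V(w(u))\le2^{-n}\quad\text{if }u\in\mathsf L,\qquad\qquad V(w(u))\ge1\quad\text{if }u\notin\mathsf L.$$

(ii) *Upper bound. For a box problem of size $S$, a point $w_0\in\mathcal W\cap\mathbb Z^d$ and $k\ge1$, the number $V(w_0)$ can be computed to within $1/k$ in space polynomial in $S$ and $k$.*

**Corollary 2.1.** *There is $c>0$ for which the following hold.*

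(i) *If a polynomial time algorithm approximates the value of every box problem to within an additive error $1/3$, or to within a factor $2^{d^c}$, then* P = PSPACE. *For a randomized algorithm the conclusion is* BPP = PSPACE.

(ii) *Suppose the value function of every box problem is uniformly within $1/3$ of a ReLU network with rational weights, whose description length is polynomial in the size of the problem. Then* PSPACE $\subset$ P/poly.

**Proof.** Apply Theorem 2.1(i) to a PSPACE-complete language. Since $d$ is polynomial in $n$, either approximation in (i) decides $\mathsf L$ when $c$ is small. For (ii), a single function $V$ serves all inputs of length $n$, and a ReLU network can be evaluated in time polynomial in its description length. □

Next we drop the requirement that $g$ be a circuit. A *query* at $w$ reveals the germ of $g$ at $w$, and in particular its value and all its subgradients there. Computation between queries is unrestricted.

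**Theorem 2.2.** *There is $c>0$ with the following property. For infinitely many $d$, there are data $b,\vartheta,\kappa$ and a family of convex functions $g\ge0$, such that the data, the values $g(0)$ and the Lipschitz constants are bounded by a fixed polynomial in $d$. Any randomized algorithm that, for each $g$ in the family, finds $V(0)$ to within $1/3$ with probability at least $2/3$ makes at least $2^{d^c}$ queries in the worst case.*

The lower bounds pass through a problem without state constraints. For a nonnegative, nondecreasing control $U$ with values in $\mathbb R^d$, let

$$J^\uparrow(w,U)=\mathbb E\int_0^\infty e^{-t}g(w+\vartheta t+Z_t+U_t)\,dt.$$

Call $w$ *costly* if $J^\uparrow(w,U)\ge1$ for every such control on every system. Call $w$ *cheap* if $J^\uparrow(w,U)\le2^{-n-1}$ for some continuous, nonanticipating function $U$ of $Z$ with $\sup_t\|U_t\|\le C$.

**Proposition 2.1.** *Let $\mathsf L\in$ PSPACE. In time polynomial in $n$, one can construct $d$, $\vartheta\in\mathbb Z^d$, a convex circuit $g\ge0$ and an affine map $w:\{0,1\}^n\to\mathbb Z^d$, all written in unary, with the following property. For large $n$, the point $w(u)$ is cheap if $u\in\mathsf L$ and costly otherwise.*

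This is proved in Sections 4 and 5. Two lemmas take us from it to box problems.

**Lemma 2.1.** *In a box problem, from any initial point and on any system, there is a control whose state stays in $\frac12\mathcal W$. Its cost is bounded by a polynomial in $d$, $b$, $\|\vartheta\|$, $\|\kappa\|$ and $\max_{\mathcal W}g$.*

**Proof.** Jump to the origin, and then reflect each coordinate at $\pm b/2$. Itô's formula for the square of coordinate $i$ shows that its expected total pushing during $(0,t]$ is at most $(|\vartheta_i|+1/b)t$. □

For a Brownian motion of polynomial dimension, put

$$T=2n\wedge\inf\{t:\max_i|Z_t^i|\ge4n\}.$$

Each coordinate reaches $\pm4n$ before time $2n$ with probability at most $2e^{-4n}$. Hence

$$\mathbb Ee^{-T}\le Ce^{-2n}.\tag{2.2}$$

**Lemma 2.2.** *Let $g\ge0$. Suppose that $d$, $\|\vartheta\|$, $\|w\|$, $g(0)$ and the Lipschitz constant of $g$ are polynomial. There are polynomial $b$ and $\kappa$, depending only on these bounds and the bound in the definition of cheapness, such that for large $n$ we have $V(w)\le2^{-n}$ if $w$ is cheap and $V(w)\ge1$ if $w$ is costly.*

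**Proof.** Let $\kappa^+=0$, and let each entry of $\kappa^-$ be an integer exceeding the Lipschitz constant of $g$. By Fubini's theorem, every admissible $U=(U^+,U^-)$ satisfies

$$J(w,U)=\mathbb E\int_0^\infty e^{-t}\big[g(W_t)+\kappa^-\cdot U_t^-\big]dt\ \ge\ \mathbb E\int_0^\infty e^{-t}g(W_t+U^-_t)\,dt=J^\uparrow(w,U^+).$$

This deals with costly points.

For a cheap point, follow the corresponding monotone control until time $T$. The state is bounded by a polynomial up to that time, and we take $b$ larger than this bound. After $T$, use Lemma 2.1. By (2.2), the total cost is at most $2^{-n-1}+Ce^{-2n}$. □

**Proof of Theorem 2.1.** Part (i) follows from Proposition 2.1 and Lemma 2.2. Part (ii) is proved in the Appendix. □

**Remark 2.1.** The cheap controls constructed below increase at a rate bounded by a polynomial $R$. The gap in Proposition 2.1 therefore also holds for drift control with rates in $[0,R]^d$. The HJB equation of that problem is the semilinear equation

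$$\psi-\vartheta\cdot D\psi-\tfrac12\Delta\psi+R\sum_i(\partial_i\psi)^-=g\qquad\text{on }\mathbb R^d.$$

## 3. Multiclass queueing networks

Consider an open network of single-server stations. Jobs of type $\tau$ arrive in a Poisson stream of rate $\lambda_\tau$ and visit a fixed list of distinct stations, with independent exponential service times. A *class* is a type together with a position on its route.

The column $M_k$ of the workload matrix $M$ lists the mean work that a class $k$ job still requires from each station. Write $M_\tau$ for the column of the first class of type $\tau$. The network is critically loaded if $\sum_\tau\lambda_\tau M_\tau=\mathbf 1$. The covariance matrix of the work input is

$$\Sigma=\sum_\tau\lambda_\tau\big(M_\tau M_\tau'+\operatorname{diag}(M_\tau)^2\big).$$

In the workload form of the BCP [10, 11], one chooses an adapted queue length process $Q\ge0$ and an adapted, nondecreasing idleness process $I\ge0$ such that

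$$MQ_t=Y_t:=y+\theta t+\Sigma^{1/2}Z_t+I_t.\tag{3.1}$$

The drift $\theta$ records the second-order difference between load and capacity. Given holding costs $h$, let $V^{\rm net}(y)$ be the infimum of $\mathbb E\int_0^\infty e^{-t}h\cdot Q_t\,dt$.

**Theorem 3.1.** *Let $\mathsf L\in$ PSPACE. In time polynomial in $n$, one can construct a critically loaded network, a drift $\theta$, positive holding costs, a positive integer $B$ and an affine map $y(\cdot)$, all written in unary, such that for large $n$,*

$$V^{\rm net}(y(u))\le B+\tfrac14\quad\text{if }u\in\mathsf L,\qquad\qquad V^{\rm net}(y(u))\ge B+\tfrac34\quad\text{if }u\notin\mathsf L.$$

*Consequently, unless* P = PSPACE, *no algorithm computes $V^{\rm net}$ with relative error $\varepsilon$ in time polynomial in the size of the data and $1/\varepsilon$.*

**Proof.** Take $g$, $\vartheta$ and $w(\cdot)$ from Proposition 2.1.

*The linear program.* Let $a^0$ be the vector of constants $a_{kl}$ in (2.1). Replace it by a variable $a$, and call the resulting output $\Phi(w,a)$, where $(w,a)\in\mathbb R^e$. The function $\Phi$ is convex, positively homogeneous and nondecreasing in $a$, and $\Phi(\cdot,a^0)=g$.

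Since $\lambda_{klj}\ge0$, the number $\Phi(w,a)$ is the minimum of $v_s$ over $(\omega,v,\zeta)$ subject to

$$\omega=w,\qquad v_k-\beta_{kl}\cdot\omega-\sum_{j<k}\lambda_{klj}v_j-\zeta_{kl}=a_{kl},\qquad\zeta\ge0.$$

Splitting the free variables into positive and negative parts gives

$$\Phi(p)=\min\{c\cdot z:\tilde Mz=p,\ z\ge0\},\qquad p\in\mathbb R^e.$$

The true gate values provide a continuous minimizer $z(p)$ with $\|z(p)\|\le C\|p\|$. Append to $\tilde M$ a zero column of cost zero.

Let $C_1\ge2$ be a polynomial integer exceeding the Lipschitz constant of $\Phi$ and the absolute values of the entries of $\tilde M$ and $c$. Put $K=eC_1^2$, and for $(\mu,p)\in\mathbb R\times\mathbb R^e$ define

$$\pi(\mu,p)=p-C_1\mu\mathbf 1,\qquad\hat\Phi(\mu,p)=\Phi(\pi(\mu,p))+K\mu.$$

Then $\hat\Phi$ is sublinear, and it is nondecreasing in $\mu$ and in the $a$-coordinates.

*The network.* There is one station for each coordinate of $(\mu,w,a)$. Let $\nu>0$ be small.

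For each column $\tilde M_k$, introduce a type with arrival rate $\nu$ that visits all stations in order. Its mean service times are the entries of $(1,\tilde M_k+C_1\mathbf 1)$, which are positive. Its first class is called *principal*, and has holding cost $c_k+K>0$.

At each station, add a *local* type that visits only that station. Its mean service time is $1/2$ at the $w$-stations and $\nu$ at the others. Its arrival rate is chosen to make the station critically loaded, which is possible when $\nu$ is small. Give all nonprincipal classes a positive polynomial holding cost, so large that $h_k\ge\hat\Phi(M_k)$.

This inequality also holds for the principal classes, because $\Phi(\tilde M_k)\le c_k$. By sublinearity,

$$h\cdot Q\ge\hat\Phi(MQ),\qquad Q\ge0.\tag{3.2}$$

Conversely, suppose that $Y=(\mu,p)$ satisfies

$$\|z(\pi(Y))\|\le\mu.\tag{3.3}$$

Put $z(\pi(Y))$ in the principal classes, and put the remaining mass $\mu-\|z(\pi(Y))\|$ in the principal class of the zero column. This gives $Q\ge0$ with $MQ=Y$ and $h\cdot Q=\hat\Phi(Y)$.

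Let $\Sigma_0$ be the orthogonal projection onto the $w$-coordinates. In operator norm $|\Sigma-\Sigma_0|\le C\nu$, and hence $|\Sigma^{1/2}-\Sigma_0|\le(C\nu)^{1/2}$. Choose a polynomial integer $1/\nu$ so that

$$\mathbb E\int_0^\infty e^{-t}\,\mathrm{Lip}(\hat\Phi)\,\|(\Sigma^{1/2}-\Sigma_0)Z_t\|\,dt\le\tfrac1{10}.\tag{3.4}$$

For an integer $\mu_0$ to be chosen, set

$$\theta=(0,\vartheta,0),\qquad y(u)=\big(\mu_0,\ (w(u),a^0)+C_1\mu_0\mathbf 1\big),\qquad B=K\mu_0.$$

Let a superscript $w$ denote the $w$-coordinates. Then

$$\hat\Phi\big(y(u)+\theta t+\Sigma_0Z_t+(0,I_t^w,0)\big)=B+g\big(w(u)+\vartheta t+Z^w_t+I^w_t\big).\tag{3.5}$$

*The two bounds.* By (3.2), the monotonicity of $\hat\Phi$, (3.4) and (3.5), every admissible pair $(Q,I)$ costs at least $B+J^\uparrow(w(u),I^w)-\frac1{10}$. If $u\notin\mathsf L$, this is at least $B+\frac9{10}$.

If $u\in\mathsf L$, take $I=(0,U,0)$ until time $T$, where $U$ is the cheap control. Up to that time, $Y_t-y(u)$ and $\pi(Y_t)$ are bounded by a polynomial that does not depend on $\mu_0$. Thus (3.3) holds up to time $T$ for a suitable polynomial $\mu_0$, and we choose $Q_t$ with $h\cdot Q_t=\hat\Phi(Y_t)$.

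After $T$, idle only as needed to keep the workloads nonnegative, and hold all work in the local classes. This continuation has polynomial conditional cost. By (2.2), (3.4) and (3.5), the total cost is at most $B+2^{-n-1}+\frac1{10}+Ce^{-2n}$.

Finally, a relative error of $1/(8B+8)$ separates the two cases. □

## 4. A convex form of an interactive proof

Let $\mathbb F$ be a field of prime order $q$, and let $A$ be a finite alphabet. We consider games with $m$ rounds. In round $k$ a player chooses $a_k\in A$, after which a coin $r_k\in\mathbb F$ is revealed. The input bits are treated as coins already revealed: $r_{1-i}=u_i$ for $1\le i\le n$.

The player wins if the tests

$$\mathrm{out}_k(a_k,r)=\mathrm{in}_{k+1}(a_{k+1},r),\qquad0\le k\le m,\tag{4.1}$$

all hold. Here $a_0$ and $a_{m+1}$ are fixed dummy letters. Both sides of test $k$ take values in $\mathbb F$, and depend on $r$ only through the coordinates in a set $S_k\subset\{1-n,\dots,k\}$.

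Our coins will not be exactly uniform. A *coin sequence* consists of a filtration $\mathcal G_0\subset\dots\subset\mathcal G_m$ and $\mathcal G_k$-measurable variables $r_k$ satisfying

$$\mathbb P(r_k=c\mid\mathcal G_{k-1})\le2/q,\qquad c\in\mathbb F,\quad1\le k\le m.\tag{4.2}$$

A sequence is *predictable* if its $k$th term is $\mathcal G_{k-1}$-measurable.

The next lemma is the protocol of [16, 20, 22], arranged so that the alphabet is small and each test is local.

**Lemma 4.1.** *Let $\mathsf L\in$ PSPACE. In time polynomial in $n$, one can tabulate a game with $|S_k|\le4$ and the following properties. If $u\in\mathsf L$, some strategy $a_k=a_k(r_1,\dots,r_{k-1})$ wins for every $r$. If $u\notin\mathsf L$, then for every coin sequence, every predictable choice of letters wins with probability at most $1/2$.*

**Proof.** The reduction of Stockmeyer and Meyer [23] produces, in polynomial time, a formula

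$$Q_1v_1\cdots Q_lv_l\ \bigwedge_{j=1}^pC_j(u,v)$$

that is true exactly when $u\in\mathsf L$. Each $Q_i$ is $\forall$ or $\exists$, and each clause has at most three literals.

We may assume that each $v_i$ occurs at most three times. To arrange this, give each occurrence its own copy, quantify the copies existentially after all other variables, and tie them to $v_i$ by a cycle of implications.

Identify each clause with its multilinear polynomial over $\mathbb F$. For fixed $u$, the product $P=\prod_jC_j$ has degree at most three in each $v_i$. For a polynomial $F$, let $F_0$ and $F_1$ be its restrictions to $v_i=0$ and $v_i=1$, and define

$$\forall_iF=F_0F_1,\qquad\exists_iF=F_0+F_1-F_0F_1,\qquad R_iF=(1-v_i)F_0+v_iF_1.$$

Let $O_1,\dots,O_\mu$ be the list

$$Q_1,R_1,\quad Q_2,R_1,R_2,\quad\dots,\quad Q_l,R_1,\dots,R_l.$$

Set $P_\mu=P$ and $P_{k-1}=O_kP_k$. The operators $R_i$ preserve values at Boolean points, so the constant $P_0$ is the truth value of the formula. The quantifiers are applied only to multilinear polynomials, so each $P_k$ has degree at most three in each variable.

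Let $m=\mu+p$, and take a prime $q\in[12m,24m]$. Let $A$ be the set of univariate polynomials over $\mathbb F$ of degree at most three. Write $i(k)$ for the index of the variable on which $O_k$ acts. Put $v^0=0$, and obtain $v^k$ from $v^{k-1}$ by replacing coordinate $i(k)$ with $r_k$.

For $1\le k\le\mu$, regard $a\in A$ as a polynomial in $v_{i(k)}$, and define

$$\mathrm{in}_k(a,r)=(O_ka)(v^{k-1}_{i(k)}),\qquad\mathrm{out}_k(a,r)=a(r_k).$$

For $k=\mu+j$ with $1\le j\le p$, define

$$\mathrm{in}_k(a,r)=C_j(u,v^\mu)\,a(0),\qquad\mathrm{out}_k(a,r)=a(0).$$

Finally, put $\mathrm{out}_0=\mathrm{in}_{m+1}=1$. Each test involves at most four coordinates of $r$, so the tables have polynomial size.

For $k\le\mu$, let $a_k^*$ be $P_k$ as a polynomial in $v_{i(k)}$, with the other variables fixed at $v^{k-1}$. Let $a^*_{\mu+j}$ be the constant $\prod_{j'>j}C_{j'}(u,v^\mu)$. These letters are predictable. Put $c_0^*=P_0$ and $c_k^*=\mathrm{out}_k(a_k^*,r)$ for $k\ge1$. Then

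$$\mathrm{in}_k(a_k^*,r)=c^*_{k-1}\quad(1\le k\le m),\qquad c_m^*=1.$$

Thus $a^*$ always wins when $P_0=1$.

Suppose that $P_0=0$ and that a sequence $a$ wins. Put $c_k=\mathrm{out}_k(a_k,r)$. Since $c_0\ne c_0^*$ and $c_m=c_m^*$, there is $k$ with $c_{k-1}\ne c_{k-1}^*$ and $c_k=c_k^*$. This cannot happen for $k>\mu$, since there $c_k$ and $r$ determine $c_{k-1}$. Hence $k\le\mu$, the polynomial $a_k-a_k^*$ is nonzero, and $r_k$ is one of its at most three roots. By (4.2), the probability that this occurs for some $k$ is at most $6m/q\le1/2$. □

We now relax the letters to vectors. Let $\xi$ consist of the *blocks* $x_k\in\mathbb R^A$ for $1\le k\le m$, and $y_i\in\mathbb R^{\mathbb F}$ for $1-n\le i\le m$. Write $(x,\mathbf e_r)$ for the vector with $y_i=\mathbf e_{r_i}$. Write $(\mathbf e_a,\mathbf e_r)$ if, in addition, $x_k=\mathbf e_{a_k}$.

**Definition 4.1.** Let $D\ge0$ be a convex function of $\xi$.

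(i) The input $u$ is *winning* for $D$ if there is a strategy $a_k(r_1,\dots,r_{k-1})$ such that, for every $r$, the function $D$ vanishes on $\{0\le\xi\le(\mathbf e_a,\mathbf e_r)\}$.

(ii) The input $u$ is *losing* for $D$ if $\mathbb E[D(x,\mathbf e_r)\wedge1]\ge1/2$ for every coin sequence and every predictable sequence of probability vectors $x_k$.

Let $x_0$ and $x_{m+1}$ be the unit vectors at the dummy letters. Define $D=\sum_{k=0}^mD_k$, where

$$\begin{aligned}D_k(\xi)=\sum_{\rho\in\mathbb F^{S_k}}\sum_{c\in\mathbb F}\Big(&x_k\{a:\mathrm{out}_k(a,\rho)=c\}+x_{k+1}\{a:\mathrm{in}_{k+1}(a,\rho)\ne c\}\\&-1+\sum_{i\in S_k}\big(y_i(\rho_i)-1\big)\Big)^+.\end{aligned}\tag{4.3}$$

This is a sum of polynomially many positive parts of affine functions. It is convex and nondecreasing, and it does not depend on $u$.

**Lemma 4.2.** *An input is winning for $D$ if it belongs to $\mathsf L$, and losing otherwise.*

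**Proof.** Let the $x_k$ be probability vectors. At $(x,\mathbf e_r)$, the terms of (4.3) with $\rho\ne r|_{S_k}$ vanish. Therefore

$$D_k(x,\mathbf e_r)=d_{\rm TV}\big(\text{law of }\mathrm{out}_k(\cdot,r)\text{ under }x_k,\ \text{law of }\mathrm{in}_{k+1}(\cdot,r)\text{ under }x_{k+1}\big).\tag{4.4}$$

A strategy that always wins gives $D(\mathbf e_a,\mathbf e_r)=0$. The first assertion now follows from monotonicity.

Let $u\notin\mathsf L$, and let $x$ be predictable. Take the maximal coupling of the two laws in (4.4), and lift it to letters using their conditional laws. This gives a $\mathcal G_k$-measurable coupling $\pi_k$ of $x_k$ and $x_{k+1}$, under which test $k$ fails with probability $D_k(x,\mathbf e_r)$.

Using auxiliary uniform variables independent of $\mathcal G_m$, draw $a_{k+1}$ from $\pi_k(\cdot\mid a_k)$, successively in $k$. Add the auxiliary variables to every $\mathcal G_k$. This preserves (4.2) and makes $a$ predictable.

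Conditionally on the original $\mathcal G_m$, induction shows that $(a_k,a_{k+1})$ has law $\pi_k$. The conditional probability that some test fails is therefore at most $D(x,\mathbf e_r)\wedge1$. By Lemma 4.1, the unconditional probability is at least $1/2$. □

**Corollary 4.1.** *It is PSPACE-hard to decide whether the value of a multistage stochastic linear program is zero or at least $1/2$. This holds when the constraint matrix and costs are deterministic with entries in $\{0,\pm1\}$, and the noise consists of independent, uniformly distributed unit vectors entering only the right-hand side.*

**Proof.** At stage $k$, choose a probability vector $x_k$ and then observe $y_k=\mathbf e_{r_k}$. At a final stage, introduce one nonnegative variable dominating each affine function in (4.3), and minimize the expected sum of these variables. Apply Lemma 4.2. □

## 5. Brownian embedding

Throughout this section, $D\ge0$ is any convex function with Lipschitz constant at most an integer $\Lambda\ge1$. The numbers $m$, $q$, $|A|$, $\Lambda$ and $D(0)$ are polynomial. Let $\xi^u$ have input blocks $\mathbf e_{u_i}$, and all other blocks zero.

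We first force the order of play with a cost that depends on time and on a scalar Brownian motion $z$. Set

$$M=mq,\qquad\eta=\frac1{200mM},\qquad\delta=\frac{\eta^4}{10^4\Lambda},\qquad\tau_k=\frac{k-1}m,\qquad\sigma_k=\tau_k+\frac1{2m}.$$

The $k$th coin will be

$$r_k=\lfloor Mz_{\sigma_k}\rfloor\bmod q.\tag{5.1}$$

Call $[j/M,(j+1)/M]$ a *cell* of class $j\bmod q$. Choose piecewise polynomial $C^2$ functions with values in $[0,1]$ and polynomial $C^2$ norms, as follows.

- The function $\chi$ is supported in $[\delta,4\delta]$ and equals one on $[2\delta,3\delta]$.
- The function $\zeta$ is supported in $[-6,6]$ and equals one on $[-5,5]$.
- For $c\in\mathbb F$, the function $\psi_c$ is supported in the cells of class $c$ contained in $[-5,5]$. In each such cell it vanishes within distance $\eta$ of the endpoints, and equals one at distance at least $2\eta$ from them.

Put $\varphi_k(t,z)=\chi(t-\tau_k)\zeta(z)$ and $\varphi_{kc}(t,z)=\chi(t-\sigma_k)\psi_c(z)$. With $\beta$ running over the blocks, define

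$$\begin{aligned}f(t,z,\xi)={}&D(\xi)+\Lambda\sum_\beta\big(\langle\xi_\beta\rangle-1\big)^+\\&+\frac{2\Lambda}\delta\sum_{k=1}^m\Big[\big(\varphi_k(t,z)-\langle x_k\rangle\big)^++\sum_{c\in\mathbb F}\big(\varphi_{kc}(t,z)-y_k(c)\big)^+\Big].\end{aligned}\tag{5.2}$$

The last line requires each block to be filled on time. The second term penalizes any later addition to it.

**Lemma 5.1.** (i) *If $u$ is winning, there is a continuous, nondecreasing, nonanticipating function $\xi(\cdot)$ of $z$, starting at $\xi^u$, whose entries are at most one and increase at rate at most $1/\delta$, such that*

$$\mathbb Ef(t,z_t,\xi(t))\le\tfrac1{100},\qquad t\ge0.$$

(ii) *If $u$ is losing, then every adapted, nondecreasing process with $\xi(0)\ge\xi^u$, on every system, satisfies*

$$\mathbb E\int_0^2f(t,z_t,\xi(t))\,dt\ge\tfrac14.$$

**Proof.** (i) Play the winning strategy against the coins (5.1). Raise $x_k(a_k)$ linearly from zero to one during $[\tau_k,\tau_k+\delta]$. Raise $y_k(r_k)$ in the same way during $[\sigma_k,\sigma_k+\delta]$.

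The only terms of (5.2) that can be nonzero are those involving $\varphi_{kc}$ with $c\ne r_k$. At any time, at most one of these is nonzero. For this to happen we need $0\le t-\sigma_k\le4\delta$ and $|z_t-z_{\sigma_k}|\ge\eta$. The fourth moment bound gives

$$\mathbb Ef(t,z_t,\xi(t))\le\frac{2\Lambda}\delta\cdot\frac{3(4\delta)^2}{\eta^4}\le\frac1{100}.$$

(ii) Let $\mathcal G_{k-1}=\mathcal F_{\tau_k+3\delta}$ for $1\le k\le m+1$. Given $\mathcal G_{k-1}$, the variable $z_{\sigma_k}$ is Gaussian with variance at least $1/(4m)$, so its density $p$ is at most $\sqrt m$. Every unimodal density satisfies

$$\sum_{j\in\mathbb Z}p(s+j\ell)\le\ell^{-1}+\sup p,\qquad s\in\mathbb R,\ \ell>0.\tag{5.3}$$

Taking $\ell=q/M$ and integrating over one cell gives

$$\mathbb P(r_k=c\mid\mathcal G_{k-1})\le\frac1q+\frac{\sqrt m}M\le\frac2q.$$

Thus (5.1) is a coin sequence.

Let $E$ be the event on which the following hold:

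- $\sup_{t\le1}|z_t|\le4$;
- each $z_{\sigma_k}$ is at distance at least $3\eta$ from $M^{-1}\mathbb Z$;
- $|z_t-z_{\sigma_k}|\le\eta$ for every $k$ and all $t\in[\sigma_k,\sigma_k+4\delta]$.

By Doob's inequality and (5.3) with $\ell=1/M$,

$$\mathbb P(E^c)\le\frac1{16}+6m\eta(M+\sqrt m)+\frac{4m\delta}{\eta^2}\le\frac14.$$

Let $\hat x_k$ be the value of the block $x_k$ at time $\tau_k+3\delta$. Put $\bar x_k=\hat x_k/\langle\hat x_k\rangle$, or use a fixed probability vector if $\hat x_k=0$. The sequence $\bar x$ is predictable. Set $\bar\xi=(\bar x,\mathbf e_r)$.

Assign a deficit $e_\beta$ to each block. For $x_k$ it is $(1-\langle\hat x_k\rangle)^+$. For $y_k$ with $k\ge1$, it is the value of $(1-y_k(r_k))^+$ at time $\sigma_k+3\delta$. For input blocks it is zero.

On $E$, we have $\varphi_k(t,z_t)=1$ throughout $[\tau_k+2\delta,\tau_k+3\delta]$, and $\varphi_{kr_k}(t,z_t)=1$ throughout $[\sigma_k+2\delta,\sigma_k+3\delta]$. Since $\xi$ is nondecreasing,

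$$\int_0^1f(t,z_t,\xi(t))\,dt\ge2\Lambda\sum_\beta e_\beta\qquad\text{on }E.\tag{5.4}$$

For $t\ge1$, monotonicity also gives $\xi_\beta(t)\ge(1-e_\beta)\bar\xi_\beta$. Hence

$$\|\xi_\beta(t)-\bar\xi_\beta\|\le\langle\xi_\beta(t)\rangle-(1-e_\beta)+e_\beta\le\big(\langle\xi_\beta(t)\rangle-1\big)^++2e_\beta.$$

Since $D$ is $\Lambda$-Lipschitz, it follows that

$$D(\bar\xi)\le f(t,z_t,\xi(t))+2\Lambda\sum_\beta e_\beta,\qquad t\ge1.$$

Integrate over $[1,2]$ and use (5.4). We obtain $D(\bar\xi)\le\int_0^2f\,dt$ on $E$. As $u$ is losing,

$$\mathbb E\int_0^2f\,dt\ge\mathbb E[D(\bar\xi)\wedge1]-\mathbb P(E^c)\ge\tfrac14.\qquad□$$

The function $f$ is convex in $\xi$, but not in $(t,z)$. We now correct this with the martingale (1.4).

**Lemma 5.2.** *In polynomial time one can construct a convex function $\tilde f(t,z,\xi)=D(\xi)+f_0(t,z,\xi)$ with the following properties. The function $f_0$ is a nonnegative combination of gates of depth at most two, has polynomial size, and depends on $D$ only through $\Lambda$. For every random vector $\xi$,*

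$$\mathbb E\tilde f(t,z_t,\xi)\ge\mathbb Ef(t,z_t,\xi)-\tfrac1{100},\qquad0\le t\le2,\tag{5.5}$$

$$\mathbb E\tilde f(t,z_t,\xi)\le\mathbb Ef(t,z_t,\xi)+\tfrac1{100},\qquad0\le t\le2n.\tag{5.6}$$

**Proof.** The Hessian of $\Gamma$ is positive definite everywhere, because the two linear forms in (1.4) are independent. Each $\varphi\in\{\varphi_k,\varphi_{kc}\}$ is supported in the fixed rectangle $[0,1]\times[-6,6]$ and has polynomial second derivatives. There is therefore a polynomial integer $K$ such that every $\varphi+K\Gamma$ is convex on $\mathbb R^2$. For a linear function $\ell$,

$$(\varphi-\ell(\xi))^++K\Gamma=\max\{\varphi+K\Gamma-\ell(\xi),\ K\Gamma\}\tag{5.7}$$

is then jointly convex in $(t,z,\xi)$.

Replace each positive part in the last line of (5.2) by the corresponding function (5.7). Since $\mathbb E\Gamma(t,z_t)=0$, this does not change the expectation of $f$.

It remains to approximate each of the convex functions $\Psi\in\{\varphi+K\Gamma,K\Gamma\}$ of two variables. Let $\hat\Psi$ be the maximum of the constant $-2K$ and the tangent planes to $\Psi$ on a grid of mesh $\delta_1$ in $[0,2]\times[-R,R]$. Then $\hat\Psi\le\Psi$ everywhere, and for $0\le t\le2$,

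$$\Psi(t,z)-\hat\Psi(t,z)\le Ce^R\delta_1^2+(1+2Ke^{|z|})\mathbf 1_{\{|z|>R\}}.$$

At $z=z_t$, the last term has expectation at most $Ce^{-R}$. Now round the coefficients of the planes to multiples of $\delta_2$. This changes $\hat\Psi$ by at most $\delta_2(1+|t|+|z|)$.

Use the rounded functions in (5.7) to define $\tilde f$. The total weight of these terms in (5.2) is polynomial. So the error in (5.5) is at most $C(e^{-R}+e^R\delta_1^2+\delta_2)$, and the error in (5.6) is at most $C\delta_2$. Choose first $R=O(\log n)$, and then polynomial integers $1/\delta_1$ and $1/\delta_2$. Since $e^R$ is polynomial, so are the number of planes and their coefficients. □

**Proposition 5.1.** *There are polynomial $d$ and $\vartheta\in\mathbb Z^d$, an affine map $w(\cdot)$ with polynomial integer values, and a convex $g\ge0$ whose Lipschitz constant and value at zero are polynomial, with the following property. For large $n$, the point $w(u)$ is cheap if $u$ is winning and costly if $u$ is losing.*

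**Proof.** *One copy.* Let $L$ be a polynomial integer bounding the Lipschitz constant of $\tilde f$. Write $w=(w_1,w_2,w_3,w')\in\mathbb R^{d_0}$, where $w'$ has the dimension of $\xi$. Choose a polynomial integer $1/\varepsilon$ such that $2L\varepsilon d_0\sqrt{2n}\le1/100$.

Take the drift $(1/\varepsilon,-1/\varepsilon,0,0)$ and the initial point $(0,0,0,\xi^u/\varepsilon)$. Define the convex function

$$h(w)=\tilde f(\varepsilon w_1,w_3,\varepsilon w')+L(\varepsilon w_1+\varepsilon w_2+w_3).$$

The first two coordinates are clocks running in opposite directions, so their drifts cancel in the linear term. That term charges for any upward push on the clocks or on the source of coins.

Given a nondecreasing control $U$ with state $W$, let $z$ be the third coordinate of $Z$, and put $\xi(t)=\xi^u+\varepsilon U'_t$. By the choice of $L$,

$$h(W_t)\ge\tilde f(t,z_t,\xi(t))+Lz_t-2L\varepsilon\|Z_t\|.\tag{5.8}$$

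If the first three coordinates of $U$ vanish, we also have

$$h(W_t)\le\tilde f(t,z_t,\xi(t))+Lz_t+2L\varepsilon\|Z_t\|.\tag{5.9}$$

If $u$ is losing, then Lemma 5.1(ii), (5.5) and (5.8) give, for every control,

$$\int_0^2\mathbb Eh(W_t)\,dt\ge\frac14-\frac4{100}=\frac{21}{100}.\tag{5.10}$$

If $u$ is winning, use the process of Lemma 5.1(i), and leave the first three coordinates uncontrolled. By (5.6) and (5.9),

$$\mathbb Eh(W_t)\le\frac3{100},\qquad0\le t\le2n.\tag{5.11}$$

*Many copies.* Let $d=Nd_0$. Repeat the drift and the initial point $N$ times to obtain $\vartheta$ and $w(u)$, and set

$$g(w^1,\dots,w^N)=100\Big(\frac1N\sum_{j=1}^Nh(w^j)-\frac1{20}\Big)^+.\tag{5.12}$$

Suppose that $u$ is losing. Inequality (5.10) holds on every system, so it applies to each copy even though the control may observe all the others. Hence

$$J^\uparrow(w(u),U)\ge e^{-2}\int_0^2\mathbb Eg(W_t)\,dt\ge100e^{-2}\Big(\frac{21}{100}-\frac2{20}\Big)>1.$$

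Suppose that $u$ is winning. Control each copy as in (5.11), using only its own noise. For fixed $t\le2n$, the variables $h(W_t^j)$ are independent and identically distributed, with mean at most $3/100$. They satisfy $|h(W^j_t)|\le C(1+\|Z_t^j\|)$, so they are subgaussian with a polynomial parameter that does not depend on $N$. Hoeffding's inequality gives

$$\mathbb Eg(W_t)\le100\int_{1/50}^\infty e^{-Ns^2/C}\,ds\le4^{-n}$$

for a suitable polynomial $N$. For $t>2n$ we have $\mathbb Eg(W_t)\le C(1+t)$. Therefore $J^\uparrow(w(u),U)\le4^{-n}+Ce^{-2n}$, which is at most $2^{-n-1}$ for large $n$. Every coordinate of this control is bounded by $1/\varepsilon$. □

**Proof of Proposition 2.1.** Apply Proposition 5.1 to the function $D$ of Lemma 4.2. By (4.3) and Lemma 5.2, formula (5.12) is a convex circuit of depth three. All its coefficients have polynomial numerators and denominators, and each step of the construction takes polynomial time. □

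## 6. Query complexity

We replace the game of Lemma 4.1 by the sum-check protocol [16] for an unknown polynomial. The last part of the proof is the algebraic query argument of Aaronson and Wigderson [1], which we include for completeness.

**Proof of Theorem 2.2.** Let $m=n$, take a prime $q\in[12n,24n]$, and keep the alphabet $A$ of Lemma 4.1. There are no input blocks, so the initial point in Proposition 5.1 is zero. Let $P$ be a polynomial on $\mathbb F^n$ of degree at most two in each variable. Define $\mathrm{out}_0=0$, $\mathrm{in}_{n+1}=P(r)$, and

$$\mathrm{in}_k(a,r)=a(0)+a(1),\qquad\mathrm{out}_k(a,r)=a(r_k),\qquad1\le k\le n.$$

Let $s(P)=\sum_{v\in\{0,1\}^n}P(v)$, and put

$$a_k^*(X)=\sum_{v\in\{0,1\}^{n-k}}P(r_1,\dots,r_{k-1},X,v).$$

If $s(P)=0$, these letters always win. If $s(P)\ne0$, the root-counting argument of Lemma 4.1 applies with $c_0^*=s(P)$ and $c_n^*=P(r)$. It shows that any predictable sequence wins with probability at most $1/2$.

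*The cost.* Define $D_k$ by (4.3) for $k<n$. The last test involves all the coins, so we treat it separately. Let $\Delta$ be the set of $\xi\ge0$ whose block sums are at most one. Put

$$\ell_\rho(\xi)=x_n\{a:a(\rho_n)\ne P(\rho)\}+4\sum_{i=1}^n\big(y_i(\rho_i)-1\big),\qquad\rho\in\mathbb F^n,$$

$$D_n(\xi)=\max\Big\{4\operatorname{dist}(\xi,\Delta),\ \max_\rho\ell_\rho(\xi)\Big\},$$

where the distance is in $\ell^1$. The function $D_n$ is convex, nonnegative and $4$-Lipschitz. It is nondecreasing on $\Delta$ and satisfies (4.4). The proof of Lemma 4.2 therefore applies to $D=\sum_kD_k$.

Proposition 5.1 and Lemma 2.2 now give a cost $g_P$ for which

$$V(0)\le2^{-n}\quad\text{if }s(P)=0,\qquad\qquad V(0)\ge1\quad\text{otherwise}.$$

All the other data are independent of $P$, and $d\ge n$.

*Simulating a query.* Given $\xi$, let $\bar\xi$ be a nearest point of $\Delta$. At most one $\rho$ has $\bar y_i(\rho_i)>1/2$ for every $i$. For any other $\rho$ we have $\ell_\rho(\bar\xi)\le-1$, and hence

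$$\ell_\rho(\xi)\le4\operatorname{dist}(\xi,\Delta)-1.$$

Thus the germ of $D_n$ at $\xi$ is determined by at most one value of $P$, at a point determined by $\xi$. By (5.12), a query to $g_P$ can be answered with at most $N$ evaluations of $P$.

*The lower bound.* Let $\mathcal P_0$ be the space of polynomials of degree at most two in each variable that vanish on $\{0,1\}^n$. Let $\iota_v$ be the multilinear indicator of $v\in\{0,1\}^n$. We compare the random polynomials $P_0$ and $P_0+\iota_v$, where $P_0\in\mathcal P_0$ and $v$ are independent and uniform. Their sums $s(\cdot)$ are zero and one, respectively.

Fix the internal randomness of an algorithm that makes at most $k$ evaluations. Fix also a transcript of its query points and their answers. The multilinear polynomials vanishing at these points form a space of dimension at least $2^n-k$. A multilinear polynomial is determined by its values on the cube. Hence, for at least $2^n-k$ choices of $v$, some member $F$ of this space has $F(v)=1$.

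For such $v$, the polynomial $F\iota_v$ lies in $\iota_v+\mathcal P_0$ and vanishes at all the query points. Since $P_0+F\iota_v$ and $P_0+\iota_v$ have the same law, the transcript has the same probability under $P_0+\iota_v$ as under $P_0$. Averaging over $v$ shows that the two laws of the transcript are within $k2^{-n}$ in total variation.

Success with probability $2/3$ thus requires $k\ge2^n/3$, and so at least $2^n/(3N)$ queries to $g_P$. Since $N$ and $d$ are polynomial in $n$, the theorem follows. □

## APPENDIX

**Proof of Theorem 2.1(ii).** In this proof, $C$ denotes a polynomial in $S$. Let $1/\eta\ge4$ be an integer, and put $h=\eta^5$ and $\delta=h^2$.

Let $X_j$ be the increment of $\vartheta t+Z_t$ over $((j-1)h,jh]$. Obtain $\hat X_j$ by rounding each coordinate to the nearest point of $\delta\mathbb Z\cap[-1,1]$, and set $X_0=\hat X_0=0$. A fourth moment bound gives $\mathbb E\|X_j-\hat X_j\|\le Ch^2$.

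Put $c(v)=\kappa^+\cdot v^++\kappa^-\cdot v^-$. Let $\hat V$ be the minimum of

$$\mathbb E\sum_{0\le j<1/(\eta h)}e^{-jh}\big[c(\omega_j-\omega_{j-1}-\hat X_j)+hg(\omega_j)\big]$$

over adapted sequences $\omega_j\in(1-\eta)\mathcal W\cap\delta\mathbb Z^d$, where $\omega_{-1}=w_0$.

This is a finite Markov decision problem, and its value is unchanged by extra randomization. It has $\eta^{-6}$ stages. Its states, actions and noise values have descriptions of length polynomial in $S$ and $1/\eta$. Depth-first evaluation of the backward recursion therefore computes $\hat V$ to within $\eta$ in polynomial space. It remains to show that $|V(w_0)-\hat V|\le C\eta$.

Given an optimal discrete policy, jump to $\omega_j$ at time $jh$, and apply no control in between. Switch to the control of Lemma 2.1 at time $1/\eta$, or earlier if some coordinate moves by $\eta$ within one step. The state then stays in $\mathcal W$. The probability of an early switch in a given step is at most $Ch^2/\eta^4$. Hence

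$$V(w_0)\le\hat V+C\big(\sqrt h+h/\eta^4+e^{-1/\eta}\big)\le\hat V+C\eta.$$

Conversely, take an $\eta$-optimal control, and mix it with the control of Lemma 2.1, with weights $1-2\eta$ and $2\eta$. The resulting control $U$ keeps the state in $(1-\eta)\mathcal W$. By convexity, its cost is at most $V(w_0)+C\eta\le C$.

For each $i$, at least one of $\kappa_i^+$ and $\kappa_i^-$ is at least one. The state equation bounds the difference between the upward and downward pushing in that coordinate by $2b+|\vartheta_i|t+|Z^i_t|$. Therefore

$$\mathbb E\int_{[0,\infty)}e^{-t}\,d\|U_t\|\le C.\tag{A.1}$$

Let $\omega_j$ be $W_{jh}$ rounded toward zero to the grid. Since $c$ is subadditive, the discrete control cost exceeds that of $U$ by at most $Ch$ in expectation. By (A.1) and the Lipschitz property of $g$, the expected running costs differ by at most $C\sqrt h$, after the nonnegative cost beyond time $1/\eta$ is discarded. Thus $\hat V\le V(w_0)+C\eta$. □
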